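# Factoriality, fullness and simplicity for Hecke operator algebras of Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(W,S)$ be an irreducible Coxeter system of finite rank that is neither finite nor affine. We prove that, for every multiparameter, its Hecke von Neumann algebra is the direct sum of a full II$_1$ factor and a finite-dimensional algebra. We determine exactly when it is a factor, and exactly when the reduced Hecke C\*-algebra is simple or has a unique trace.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite and length function $|\cdot|$. Fix numbers $q_s>0$, with $q_s=q_t$ when $s$ and $t$ are conjugate, and put $p_s=q_s^{1/2}-q_s^{-1/2}$. Let $\lambda$ be the left regular representation of $W$, and let $\mathbf 1_X$ be the projection of $\ell^2W$ onto $\ell^2X$. Set

$$T_s=\lambda_s+p_s\mathbf 1_{\mathfrak a_s},\qquad \mathfrak a_s=\{v\in W:|sv|<|v|\},\tag{1}$$

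and $T_w=T_{s_1}\cdots T_{s_n}$ for a reduced word $w=s_1\cdots s_n$. The $T_w$ span the Iwahori–Hecke algebra $\mathcal H$. Its norm closure $A=C^*_{r,q}(W)$ is the reduced Hecke C\*-algebra. Its weak closure $M=\mathcal N_q(W)$ is the Hecke von Neumann algebra.

These algebras arise in the $L^2$-cohomology of buildings [Dym, DDJO], and a basic problem is to determine the center of $M$; see [Da, Ch. 19] and [Ga]. The finite and affine cases are classical. We say that $(W,S)$ has *indefinite type* if it is irreducible and neither finite nor affine.

### Previous results in indefinite type

- For $q=1$, the algebra $A$ is simple with a unique trace (Fendler [Fe], Cornulier [Co]).
- If $W$ is a free product of standard parabolic subgroups, then $M$ is a free product, and its center is known from Dykema [Dyk] and Ueda [Ue].
- For right-angled $W$, Garncarek [Ga] (one parameter) and Raum–Skalski [RS] (all parameters) proved that $M$ is a factor plus finitely many copies of $\mathbb C$. Klisse [Kl] characterized simplicity of $A$ in this case, following Caspers–Klisse–Larsen [CKL].
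- For general $W$, Marquis–Raum [MR] proved that the algebraic Hecke algebra $\mathcal H$ has trivial center. They predicted that a decomposition like the right-angled one should exist for all Hecke von Neumann algebras of indefinite type.

### New results

We prove this prediction and settle the corresponding C\*-problem. Put

$$\bar q_s=\min(q_s,q_s^{-1}),\qquad \bar q_w=\bar q_{s_1}\cdots\bar q_{s_n}\ \ (w=s_1\cdots s_n\text{ reduced}),\qquad \beta_n=\sum_{|w|=n}\bar q_w .$$

A *discrete series* is a finite-dimensional irreducible $*$-representation $\pi$ of $\mathcal H$, taken up to equivalence, with $\sum_w\|\pi(T_w)\|^2<\infty$. A subset $J\subset S$ is *spherical* if $W_J=\langle J\rangle$ is finite.

**Theorem A.** *Let $(W,S)$ have indefinite type and let $q$ be arbitrary.*

1. *$M=M_c\oplus M_d$, where $M_c$ is a full II$_1$ factor and $M_d$ is finite-dimensional, possibly zero.*
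2. *The simple summands of $M_d$ correspond to the discrete series, of which there are at most $\sum_{J\text{ spherical}}|W_J|$. The center of $M$ is spanned by $1$ and the elements $\sum_w\overline{\operatorname{Tr}\pi(T_w)}\,T_w$, for $\pi$ a discrete series.*
3. *$M$ is a factor if and only if $\sum_n\beta_n=\infty$.*

**Theorem B.** *Under the same hypotheses, the following are equivalent: (i) $A$ is simple; (ii) $A$ has a unique tracial state; (iii) $\limsup_n\beta_n^{1/n}>1$.*

For a single parameter $q$, let $q_0$ be the radius of convergence of the growth series of $W$. Then $M$ is a factor exactly for $q\in[q_0,q_0^{-1}]$, and $A$ is simple exactly for $q\in(q_0,q_0^{-1})$. The theorems cover, for example, the hyperbolic triangle groups and the Weyl group of $E_{10}$, which do not split as amalgams. Reducible systems give tensor products of irreducible ones.

**Corollary C.** *Let $G$ be a closed, type-preserving, Weyl-transitive automorphism group of a thick locally finite building of indefinite type, and let $B$ be a chamber stabilizer. Then $\ell^2(G/B)$ is the direct sum of one factor representation of type II and finitely many irreducible representations.*

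Indeed, the commutant of $G$ is the weak closure of $C_c(B\backslash G/B)\cong\mathcal H$, where $q_s+1$ is the size of an $s$-panel [Da, §19.1]. The vector $\delta_B$ is separating for the commutant and induces the canonical trace, so the commutant is isomorphic to $M$.

### The idea

For $W=(\mathbb Z/2)^{*k}$, the algebra $M$ is a free product of copies of $\mathbb C^2$, and $q_s$ specifies the state on the $s$-th copy. Unless $q_s=1$, this copy has no unitary of trace zero, so the classical averaging arguments do not apply.

Ueda [Ue, §3] overcame the lack of suitable unitaries in free products by changing the state on one free factor to a state with a large centralizer. Freeness almost survives, because the change is felt only at one end of a word.

Our argument has a similar feature, but applies to arbitrary $W$, where there is no freeness. We change all the states at once, from $q_s$ to $1$, which replaces $T_w$ by the unitary $\lambda_w$. For suitable long random words, the change is again felt essentially only at one end (§4). This transfers averaging over the group to the Hecke algebra (§5). The same estimate shows that the part of $M$ not seen by the averaging is atomic (§6). A homological argument shows that this part is finite-dimensional (§7).

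## 2. Preliminaries

From now on $(W,S)$ has indefinite type. We refer to [Da] for standard facts on Coxeter groups and Hecke algebras. The letter $K$ denotes constants that depend only on $(W,S,q)$ and on choices fixed once and for all.

The state $\tau=\langle\,\cdot\,\delta_e,\delta_e\rangle$ is a faithful normal trace on $M$. We identify $L^2(M,\tau)$ with $\ell^2W$ by $T_w=\delta_w$, so $M$ acts on $\ell^2W$ on both sides. The involution is the antiunitary given by $\delta_w^*=\delta_{w^{-1}}$. We write $\rho_x\delta_v=\delta_{vx^{-1}}$.

The operator $T_s$ is self-adjoint with eigenvalues $q_s^{1/2}$ and $-q_s^{-1/2}$. Hence $\|T_s^{\pm1}\|\le\kappa:=\max_t\bar q_t^{-1/2}$, and

$$T_wT_w^*\ge\bar q_w\quad\text{in every unital $*$-representation of }\mathcal H.\tag{2}$$

Let $\chi$ be the character of $\mathcal H$ with $\chi(T_s)=q_s^{1/2}$ if $q_s\le1$, and $\chi(T_s)=-q_s^{-1/2}$ otherwise. Then $\chi(T_w)^2=\bar q_w$.

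### Half-spaces

A *half-space* is a set $w\mathfrak a_s$. Its complement is also a half-space, and the reflection $r=wsw^{-1}$ exchanges the two. The one not containing $e$ is $\{v:|rv|<|v|\}$. The edge from $w$ to $ws$ in the Cayley graph enters exactly one half-space, namely $w\mathfrak a_s$.

Let $\mathcal W(x,y)$ be the set of half-spaces containing $y$ but not $x$. Its cardinality is $d(x,y)=|x^{-1}y|$.

A tuple $(x_1,\dots,x_k)$ is *reduced* if $|x_1\cdots x_k|=\sum|x_i|$. A pair $(x,y)$ is reduced exactly when every member of $\mathcal W(x^{-1},e)$ contains $y$. In that case we call $x$ a *prefix* of $xy$, and

$$\mathcal W(e,xy)=\mathcal W(e,x)\sqcup\mathcal W(x,xy),\qquad T_x\delta_y=\delta_{xy}.$$

The *cone* $C(x)$ is the set of elements having $x$ as a prefix.

A half-space $\mathfrak k$ *splits* a set if the set meets both $\mathfrak k$ and $\mathfrak k^c$. Write $\mathfrak h\gg\mathfrak h'$ if $\mathfrak h\supsetneq\mathfrak h'$ and no half-space splits both $\mathfrak h^c$ and $\mathfrak h'$.

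### Results used from the literature

**(F1)** *There are half-spaces $\mathfrak h\gg\mathfrak h'$.*

The Niblo–Reeves cube complex of $W$ is finite-dimensional and irreducible, and $W$ acts on it essentially and without a fixed point at infinity [CH, Lemma 5.2]. By [CS, Prop. 5.1], it has two disjoint hyperplanes such that no hyperplane crosses both. Its hyperplanes are the walls of $W$, so this gives (F1).

**(F2)** *There is no left-invariant mean on $W$, and no conjugation-invariant mean on $W\setminus\{e\}$.*

Since $W$ is C\*-simple [Co], it has no nontrivial amenable normal subgroup. It contains a rank-one isometry of its Davis complex [CF], so it has a non-degenerate hyperbolically embedded subgroup [Si]. Such a group is not inner amenable if it has no nontrivial finite normal subgroup [DGO, Thm. 8.14].

**(F3)** *There is a polynomial $P$ such that $\|\lambda(f)\|\le P(n)\|f\|_2$ for all $f$ supported in the ball of radius $n$.*

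This is the rapid decay property of $W$ [CR]. It is needed only for Theorem B.

**(F4)** *One can choose a reduced word for each $w$ so that its prefixes $\phi_j(w)$ of length $\min(j,|w|)$ satisfy $d(\phi_j(w),\phi_j(w'))\le K\,d(w,w')$.*

This is the fellow traveller property of the automatic structure of [BH]. It is needed only in §7.

## 3. Barriers

Call $b\in W$ a *barrier* if $\mathcal W(e,b)$ contains three half-spaces $\mathfrak h\gg\mathfrak m_b\gg\mathfrak h'$. Note that $C(b)\subset\mathfrak m_b$. If $b$ is a barrier, then so are $b^{-1}$ and all elements of $C(b)$.

**Lemma 1.** *Let $b$ be a barrier.*

(a) *If $(a,b)$ is reduced, then $(a,v)$ is reduced for all $v\in\mathfrak m_b$.*

(b) *If $w\in C(b)$, then every member of $\mathcal W(b,w)$ is contained in $\mathfrak m_b$.*

(c) *For any $w$ and $n$, the number of $u$ such that $|u|=n$, $(u,b)$ is reduced and $w\in C(ub)$ is at most the cardinality of the ball of radius $|b|$.*

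*Proof.* (a) Every $\mathfrak k\in\mathcal W(a^{-1},e)$ contains $b$. In particular $\mathfrak h^c\notin\mathcal W(a^{-1},e)$, so both $a^{-1}$ and $e$ lie in $\mathfrak h^c$. Every such $\mathfrak k$ therefore splits $\mathfrak h^c$, and so does not split $\mathfrak m_b$. Since it contains $b$, it contains $\mathfrak m_b$.

(b) Such a half-space splits $\mathfrak h'$, so it does not split $\mathfrak m_b^c$. It omits $e\in\mathfrak m_b^c$.

(c) Let $u,u'$ be two such elements. It suffices to show that $u'$ is a prefix of $ub$, since then $d(u',ub)=|b|$. If it is not, some $\mathfrak k\in\mathcal W(e,u')$ belongs to $\mathcal W(ub,w)$. By (b) and (a),

$$u'\in\mathfrak k\subset u\mathfrak m_b\subset C(u).$$

Thus $u'=u$, which is a prefix of $ub$, a contradiction. ∎

**Lemma 2.** *There are a barrier $b$, a reflection $r$ and a finite set $F\subset C(b)$ such that:*

(a) *for every $u\in W$, one of $(u,b)$ and $(ur,b)$ is reduced;*

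(b) *every element of $F$ is a barrier, every finite tuple of elements of $F$ is reduced, and $F$ generates a subgroup of finite index.*

*Proof.* If $\mathfrak h\gg\mathfrak h'$ and $t$ is the reflection of $\mathfrak h'$, then $\mathfrak h'\gg t\mathfrak h^c$. So (F1) gives an infinite chain $\mathfrak h_1\gg\mathfrak h_2\gg\cdots$. After a translation, $e\notin\mathfrak h_1$.

Cut a geodesic from $e$ to a point of $\mathfrak h_9$ at its first vertices in $\mathfrak h_3$ and in $\mathfrak h_6$. This gives a reduced triple of barriers $(b_-,b,b_+)$, with $b_-b\,\mathfrak m_{b_+}=\mathfrak h_8$.

By Lemma 1(a), $(b^{-1},v)$ is reduced for all $v$ in the half-space $\mathfrak m_{b_-^{-1}}$. Let $r$ be the reflection of this half-space. It contains $u^{-1}$ or $ru^{-1}$, which proves (a).

Let $\mathcal G=\{g\in C(b):(g,b)\text{ is reduced}\}$. Its elements are barriers. By Lemma 1(a) and induction, every tuple in $\mathcal G$ is reduced.

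Lemma 1(a) also gives $C(b)\supset b\mathfrak m_{b_+}=b_-^{-1}\mathfrak h_8$. Let $\mathfrak k=b_-^{-1}\mathfrak h_{8+|r|}$, and let $r'$ be its reflection. If $y\in\mathfrak k$, then $y$ and $yr$ both lie in $b_-^{-1}\mathfrak h_8$, so one of them lies in $\mathcal G$. Hence

$$W=\{e,r'\}\,\mathcal G\,\{e,r\}.$$

Thus $W$ is a finite union of cosets of conjugates of $\langle\mathcal G\rangle$. By B. H. Neumann's covering lemma, $\langle\mathcal G\rangle$ has finite index. It is therefore generated by a finite subset $F$ of $\mathcal G$. ∎

Fix $b$, $r$ and $F$, and put $L=\max_{g\in F}|g|$ and $N=4L+1$. The set $F^{-1}$ also satisfies Lemma 2(b). Section 4 uses only that property, so it applies to $F^{-1}$ as well.

## 4. Changing the parameter

**Lemma 3.** *Let $g_1,\dots,g_m,g\in F$. Put $a=g_1\cdots g_{m-N}$, with $a=e$ if $m\le N$. Then*

$$T_{g_1\cdots g_m}(T_g-\lambda_g)$$

*has range in $\ell^2C(a)$ and norm at most $K$, independently of $m$.*

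*Proof.* We first show that, for all $y,v,w\in W$,

$$\langle T_y\delta_v,\delta_w\rangle\ne0\ \Longrightarrow\ |w|\ge|yv|.\tag{3}$$

Take a reduced word $y=s_1\cdots s_n$. Let $\mathfrak k_i=s_1\cdots s_{i-1}\mathfrak a_{s_i}$, with reflection $r_i$. By (1),

$$T_y=(1+p_{s_1}\mathbf 1_{\mathfrak k_1}\lambda_{r_1})\cdots(1+p_{s_n}\mathbf 1_{\mathfrak k_n}\lambda_{r_n})\,\lambda_y.$$

Since $e\notin\mathfrak k_i$, the operator $\mathbf 1_{\mathfrak k_i}\lambda_{r_i}$ sends each basis vector to zero or to a basis vector of greater length. This proves (3).

The lemma is trivial for $m\le N$, so assume $m>N$. Telescoping along a reduced word for $g$ writes $T_g-\lambda_g$ as a sum of at most $L$ terms $p_sT_t\mathbf 1_{\mathfrak a_s}\lambda_{t'}$, where $g=tst'$ and $(t,s,t')$ is reduced. Fix one term, and put

$$y_0=g_{m-N+1}\cdots g_{m-1},\qquad y=y_0g_mt.$$

*Claim: if $v\in\mathfrak a_s$ and $w$ is in the support of $T_y\delta_v$, then $(a,w)$ is reduced.*

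The half-space $g_mt\,\mathfrak a_s$ belongs to $\mathcal W(g_m,g_mts)$. So $g_mtv\in\mathfrak m_{g_m}$ by Lemma 1(b), and $(y_0,g_mtv)$ is reduced by Lemma 1(a). With (3), this gives

$$|w|\ge|yv|=|y_0|+|g_mtv|\ge|y|+|v|-4L.\tag{4}$$

Now compute $T_y\delta_v$ one letter at a time, from right to left. Each letter raises the length by one, lowers it by one, or leaves the element unchanged. Choose a sequence of such steps leading from $v$ to $w$. By (4), at most $4L<N$ steps fail to raise the length. So in one of the blocks $g_j$, with $m-N<j\le m$, every step raises the length.

After that block we are at an element $v'\in C(g_j)$. By Lemma 1(a), $(g_1\cdots g_{j-1},v')$ is reduced. Hence all remaining steps raise the length, $w=g_{m-N+1}\cdots g_{j-1}v'$, and $(a,w)$ is reduced. This proves the claim.

By the claim, $T_aT_y\mathbf 1_{\mathfrak a_s}=\lambda_aT_y\mathbf 1_{\mathfrak a_s}$. This operator has range in $\ell^2C(a)$ and norm at most $\kappa^{(N+1)L}$. Summing the terms proves the lemma. ∎

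### A random walk

Let $\gamma_1,\gamma_2,\dots$ be independent and uniformly distributed in $F\cup\{e\}$, and put $w_n=\gamma_1\cdots\gamma_n$. By Lemma 2(b), $T_{w_n}=T_{\gamma_1}\cdots T_{\gamma_n}$.

There is $\theta\in(0,1)$ such that

$$\|\mathbb E\lambda_{\gamma_1}\|\le\theta,\qquad \big\|\mathbb E\lambda_{\gamma_1}\rho_{\gamma_1}|_{\ell^2(W\setminus\{e\})}\big\|\le\theta.\tag{5}$$

Indeed, suppose one of these norms is $1$. Since $\gamma_1=e$ with positive probability, uniform convexity gives almost invariant unit vectors for $\langle F\rangle$. They yield an $\langle F\rangle$-invariant mean. Averaging it over the finitely many cosets contradicts (F2).

In particular, $\mathbb P(w_n=x)\le\theta^n$ for all $x$.

Let $w_n^{(k)}$ be obtained from the product $\gamma_1\cdots\gamma_n$ by deleting its last $k$ nontrivial factors, or all of them if there are fewer. For fixed $k$,

$$\sup_{v\in W}\mathbb P\big(v\in C(w_n^{(k)})\big)\le K_k\,(n+1)\theta^n.\tag{6}$$

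To see this, note that $w_n^{(k)}$ is either $e$ or of the form $ug$, with $g\in F$, $(u,g)$ reduced and $|u|\le nL$. By Lemma 1(c), at most $K(n+1)$ such elements are prefixes of $v$. Since $d(w_n,w_n^{(k)})\le kL$, (6) follows.

For a random operator $X$, consider the norm

$$\|X\|_{\rm row}=\|\mathbb EXX^*\|^{1/2}=\sup_{\|\xi\|=1}\big(\mathbb E\|X^*\xi\|^2\big)^{1/2}.$$

By Cauchy–Schwarz, $\|\mathbb EXZY^*\|\le\|X\|_{\rm row}\|Y\|_{\rm row}\sup\|Z\|$.

**Proposition 4.** *Put $R_n=T_{w_n}\lambda_{w_n}^{-1}$. There is a sequence $\varepsilon_m\to0$ such that $\|R_n-R_m\|_{\rm row}\le\varepsilon_m$ for all $n\ge m$.*

*Proof.* We have

$$X_n:=R_{n+1}-R_n=T_{w_n}(T_{\gamma_{n+1}}-\lambda_{\gamma_{n+1}})\lambda_{w_{n+1}}^{-1}.$$

Lemma 3 gives $X_nX_n^*\le K\mathbf 1_{C(w_n^{(N)})}$. By (6), $\|X_n\|_{\rm row}^2\le K(n+1)\theta^n$. So $\sum_n\|X_n\|_{\rm row}<\infty$. ∎

We choose $\varepsilon_m$ to work for both $F$ and $F^{-1}$. Since $R_nR_n^*=T_{w_n}T_{w_n}^*$, we obtain norm limits

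$$D_n:=\mathbb E\,T_{w_n}T_{w_n}^*\longrightarrow D,\qquad D_n':=\mathbb E\,T_{w_n}^*T_{w_n}\longrightarrow D'.$$

Both $D$ and $D'$ are positive elements of $A$ of trace $1$.

## 5. The averaging theorem

Put $\Psi_n(x)=\mathbb E\,T_{w_n}xT_{w_n}^*$. This formula defines an operator on $L^2(M)$. It also defines a completely positive map on $B(\ell^2W)$, of norm $\|D_n\|\le K$.

**Theorem 5.**

(a) *As operators on $L^2(M)$, the $\Psi_n$ converge in norm to $\xi\mapsto\langle\xi,D'\rangle D$.*

(b) *For every $a\in A$, $\|\Psi_n(a)-\tau(aD')D\|\to0$.*

*Proof of (a).* Let $\xi,\eta$ be unit vectors and let $n\ge2m$. Write $w_n=xhy$, where $x$ is the product of the first $m$ steps and $y$ is the product of the last $m$ steps. Then $x,h,y$ are independent.

Proposition 4 for $F$ gives

$$\mathbb E\|T_{w_n}^*\eta-\lambda_{hy}^{-1}T_x^*\eta\|^2\le\varepsilon_m^2 .$$

For $F^{-1}$ it gives $\mathbb E\|T_{w_n}\xi^*-\lambda_{xh}T_y\xi^*\|^2\le\varepsilon_m^2$. Applying the involution,

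$$\mathbb E\|\xi T_{w_n}^*-\rho_{xh}(\xi T_y^*)\|^2\le\varepsilon_m^2 .$$

All these random vectors are bounded in mean square, because the $D_k$ and $D'_k$ are uniformly bounded. So, up to an error $K\varepsilon_m$, the number $\langle\Psi_n\xi,\eta\rangle=\mathbb E\langle\xi T_{w_n}^*,T_{w_n}^*\eta\rangle$ equals

$$\mathbb E\big\langle\lambda_h\rho_h\,\lambda_y(\xi T_y^*),\ \rho_x^{-1}T_x^*\eta\big\rangle
=\big\langle(\mathbb E\lambda_{\gamma_1}\rho_{\gamma_1})^{n-2m}\xi_m,\ \eta_m\big\rangle .$$

Here $\xi_m=\mathbb E\lambda_y(\xi T_y^*)$ and $\eta_m=\mathbb E\rho_x^{-1}T_x^*\eta$ have norm at most $K$. Moreover,

$$\langle\xi_m,\delta_e\rangle=\mathbb E\langle\xi T_y^*,T_y^*\rangle=\langle\xi,D_m'\rangle,\qquad
\langle\delta_e,\eta_m\rangle=\mathbb E\langle T_x^*,T_x^*\eta\rangle=\langle D_m,\eta\rangle .$$

By (5),

$$\big|\langle\Psi_n\xi,\eta\rangle-\langle\xi,D_m'\rangle\langle D_m,\eta\rangle\big|\le K(\varepsilon_m+\theta^{n-2m}).$$

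Taking $m=\lfloor n/3\rfloor$ proves (a).

*Proof of (b).* Put $\Phi_k(a)=\mathbb E\lambda_{w_k}a\lambda_{w_k}^{-1}$. We first prove a form of Powers' averaging property:

$$\operatorname{dist}(\Phi_k(a),\mathbb C1)\to0\qquad(a\in A).\tag{7}$$

By (1), linearity and density, it suffices to treat operators $f\lambda_x$, where $f$ is a polynomial in indicator functions of half-spaces.

*Case $x\ne e$.* Let $\nu_k$ be the law of $w_kxw_k^{-1}$. The matrix entries of $\Phi_k(f\lambda_x)$ are dominated in modulus by those of $\|f\|_\infty\lambda(\nu_k)$. By (5), $\|\nu_k\|_2\le\theta^k$. So (F3) gives

$$\|\Phi_k(f\lambda_x)\|\le\|f\|_\infty P(2kL+|x|)\,\theta^k\to0.$$

*Case $x=e$.* Here $\Phi_k(f)$ is the function $v\mapsto\mathbb Ef(w_k^{-1}v)$. Comparing its values at $v$ and $e$, it suffices to prove that for each half-space $\mathfrak h$,

$$\sup_v\mathbb P\big(w_k\mathfrak h\text{ splits }\{e,v\}\big)\to0 .$$

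Choose $l$ so that $\mathfrak h$ splits the ball of radius $l$ about $e$. We show that the event above implies $v\in C(w_k^{(l+2)})$, so that (6) applies.

Write $w_k=g_1\cdots g_m$, listing the nontrivial steps, and put $x_i=g_1\cdots g_i$. We may assume $m>l+2$. The half-spaces $x_i\mathfrak m_{g_{i+1}}\in\mathcal W(x_i,x_{i+1})$ are distinct, and Lemma 1(a) gives

$$C(x_i)\supset x_i\mathfrak m_{g_{i+1}}\supset C(x_{i+1}).$$

Hence, for $j=m-l-1$, the ball of radius $l$ about $w_k$ lies in $C(x_j)$.

Let $\mathfrak k$ be whichever of $w_k\mathfrak h$ and $w_k\mathfrak h^c$ omits $x_j$. It meets this ball, so $\mathfrak k\in\mathcal W(x_j,w)$ for some $w\in C(x_j)$. Thus $e\notin\mathfrak k$, and Lemma 1(b) gives $\mathfrak k\subset x_{j-1}\mathfrak m_{g_j}\subset C(x_{j-1})$. If $\mathfrak k$ splits $\{e,v\}$, then $v\in C(x_{j-1})=C(w_k^{(l+2)})$. This proves (7).

Finally, $\Psi_n(a)=\mathbb E\,R_n\lambda_{w_n}a\lambda_{w_n}^{-1}R_n^*$. Replacing $R_n$ by $R_m$ gives

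$$\|\Psi_n(a)-\Psi_m(\Phi_{n-m}(a))\|\le K\varepsilon_m\|a\|.$$

With (7) and $\Psi_m(1)=D_m\to D$, this shows that $\operatorname{dist}(\Psi_n(a),\mathbb CD)\to0$. The scalar is identified by $\tau(D)=1$ and $\tau(\Psi_n(a))=\tau(aD_n')\to\tau(aD')$. ∎

## 6. The center and the ideals

Let $I$ be the closed ideal of $A$ generated by $D$. Let $\Pi_n$ be the projection onto $\ell^2\{w:|w|\ge n\}$. The next inequality controls the representations that vanish on $D$.

**Proposition 6.** *For every $n$ there is a positive element $y_n\in I$ such that*

$$\sum_{|u|=n}T_uT_u^*\le y_n+K\,\Pi_{n-|r|},$$

*where $K$ does not depend on $n$.*

*Proof.* Fix $g\in F$, and put $x=g^{N+1}$, $D_*=T_xDT_x^*\in I$ and $Q=1-\mathbf 1_{C(b)}$. By Lemma 3, each $T_x(R_{k+1}-R_k)$ has range in $\ell^2C(g)\subset\ell^2C(b)$. Since $R_0=1$, we get $QT_xR_k=QT_x$ for all $k$. Hence

$$QD_*Q=QT_xT_x^*Q\ge\kappa^{-2|x|}Q .$$

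It follows that $\|Q\xi\|\le K\|D_*^{1/2}Q\xi\|\le K\big(\|D_*^{1/2}\xi\|+\|(1-Q)\xi\|\big)$ for all $\xi$. Therefore

$$1\le K(D_*+\mathbf 1_{C(b)}).\tag{8}$$

For $|u|=n$, use Lemma 2(a) to choose $u'\in\{u,ur\}$ with $(u',b)$ reduced. Since $T_{ws}=T_wT_s^{\pm1}$ for all $w$ and $s$, we have $T_uT_u^*\le\kappa^{2|r|}T_{u'}T_{u'}^*$. By Lemma 1(a), $T_{u'}\mathbf 1_{C(b)}=\lambda_{u'}\mathbf 1_{C(b)}$ and $u'C(b)=C(u'b)$. So (8) gives

$$T_uT_u^*\le K\big(T_{u'}D_*T_{u'}^*+\mathbf 1_{C(u'b)}\big).$$

The map $u\mapsto u'$ is at most two-to-one, and $\big||u'|-n\big|\le|r|$. By Lemma 1(c), $\sum_{|u|=n}\mathbf 1_{C(u'b)}\le K\Pi_{n-|r|}$. Summing over $u$ completes the proof. ∎

### Proof of Theorem A, apart from the bound on the number of discrete series

Let $z$ be the central support of $D$ in $M$. Put $z'=1-z$, $M_c=Mz$ and $M_d=Mz'$.

**Step 1: $M_c$ is a full II$_1$ factor.** Let $(x_k)$ be a bounded sequence in $M_c$ with $\|[x_k,a]\|_2\to0$ for all $a\in M$. Put $c_k=\tau(x_kD')$. For each fixed $n$ we have $\|\Psi_n(x_k)-x_kD_n\|_2\to0$. Theorem 5(a) therefore gives $\|(x_k-c_k)D\|_2\to0$.

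The set of $a\in M$ with $\|(x_k-c_k)a\|_2\to0$ is a two-sided ideal, closed for $\|\cdot\|_2$. It contains $D$, hence $z$. So $\|x_k-c_kz\|_2\to0$.

Applied to constant sequences, this shows that $M_c$ is a factor. It also shows that all its bounded central sequences are trivial, so it is full.

If $M_c$ were finite-dimensional, then $z$ would have finite rank on $\ell^2W$, and

$$1=\tau(zD)=\lim_n\mathbb E\|z\delta_{w_n}\|^2\le\lim_n\theta^n\operatorname{rank}(z)=0 .$$

So $M_c$ has type II$_1$.

**Step 2: $M_d$ is a direct sum of matrix algebras.** Let $x\in M_d$ with $\|x\|\le1$. Every $w$ with $|w|\ge n$ has a reduced factorization $w=uv$ with $|u|=n$, and then $\langle x,\delta_w\rangle=\langle T_u^*x,\delta_v\rangle$. Since $Iz'=0$, Proposition 6 gives

$$\|\Pi_nx\|_2^2\le\sum_{|u|=n}\|T_u^*x\|_2^2\le\sum_{|u|=n}\|T_u^*z'\|_2^2\le K\|\Pi_{n-|r|}z'\|_2^2 .$$

Here $x$ and $z'$ are regarded as vectors in $\ell^2W$. The right side tends to $0$ and does not depend on $x$. So the unit ball of $M_d$ is precompact for $\|\cdot\|_2$.

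A diffuse direct summand would contain a unitary whose powers are mutually orthogonal, which is impossible. Thus $M_d$ is atomic and finite, as claimed.

**Step 3: the matrix summands of $M$ are the discrete series.** Let $\pi:Mz_\pi\cong M_k(\mathbb C)$ be a summand, and write $\tau(az_\pi)=d_\pi\operatorname{Tr}\pi(a)$. Then

$$z_\pi=d_\pi\sum_w\overline{\operatorname{Tr}\pi(T_w)}\,T_w,\qquad
k^2=\sum_w\|z_\pi\delta_w\|^2=d_\pi\sum_w\|\pi(T_w)\|_{\rm HS}^2 .$$

So $\pi$ is a discrete series.

Conversely, let $\pi$ be a discrete series and $v_0\neq0$ a vector in it. The map $v\mapsto\sum_w\langle v,\pi(T_w)v_0\rangle\delta_w$ is a nonzero intertwiner into $\ell^2W$. So $\pi$ extends normally to $M$ and defines a summand.

**Step 4: the criterion.** If a discrete series exists, then $\sum_w\bar q_w<\infty$ by (2). If this sum is finite, then $\chi$ is a discrete series. This proves part 3. ∎

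### Proof of Theorem B

Assume (iii). By (2) and Proposition 6, the inequality $\beta_n1\le y_n+K1$ holds in $A$. If $I\ne A$, passing to $A/I$ gives $\beta_n\le K$ for all $n$, contradicting (iii). So $I=A$. In particular $z=1$ and $M$ is a factor.

A nonzero closed ideal of $A$ is therefore weakly dense in $M$. Since $\tau(D')=1$, it contains an element $a$ with $\tau(aD')\ne0$. By Theorem 5(b) it contains $D$, so it equals $A$. This proves (i).

Let $\varphi$ be a tracial state on $A$. For $a\in A$,

$$\varphi(aD')=\lim_n\varphi(\Psi_n(a))=\varphi(D)\,\tau(aD').$$

By traciality, $\varphi$ and $\varphi(D)\tau$ agree on the closed ideal generated by $D'$, which is $A$. So $\varphi=\tau$. This proves (ii).

Now assume that (iii) fails. We recall the known obstruction; compare [CKL, Kl]. For $0<t<1$, the vector $\zeta_t=\sum_wt^{|w|}\chi(T_w)\delta_w$ lies in $\ell^2W$. When $|sw|>|w|$, the vector $\delta_w+\chi(T_s)\delta_{sw}$ is an eigenvector of $T_s$ with eigenvalue $\chi(T_s)$. Hence

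$$\|(T_s-\chi(T_s))\zeta_t\|\le2\kappa(1-t)\|\zeta_t\|.$$

As $t\to1$, the vector states of $\zeta_t/\|\zeta_t\|$ converge to $\chi$ on $\mathcal H$. So $\chi$ extends to a character of $A$, and both (i) and (ii) fail. ∎

## 7. There are finitely many discrete series

Let $\mathcal H_J$ be the span of the $T_w$ with $w\in W_J$. For spherical $J$, including $J=\emptyset$, this is a finite-dimensional C\*-algebra.

**Theorem 7.** *For discrete series $(\pi,V)$ and $(\pi',V')$,*

$$\sum_{k\ge0}(-1)^k\sum_{\substack{J_0\subsetneq\dots\subsetneq J_k\\ \text{spherical}}}\dim\operatorname{Hom}_{\mathcal H_{J_0}}(V,V')=\delta_{\pi,\pi'}.\tag{9}$$

This completes the proof of Theorem A. Indeed, attach to $\pi$ the vector listing the multiplicities of all irreducible $\mathcal H_J$-modules in $V$, for all spherical $J$. The left side of (9) is bilinear in these vectors, so the vectors of distinct discrete series are linearly independent. They lie in a space of dimension at most $\sum_J|W_J|$.

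For affine Hecke algebras, Euler–Poincaré orthogonality of this kind is due to Opdam and Solleveld [OS]. As in their work and in [Dym], we use a contraction of controlled growth.

### A contraction of the Davis complex

Let $\Sigma$ be the Davis complex. Its simplices are the chains

$$\sigma=(wW_{J_0}\subsetneq\dots\subsetneq wW_{J_k})$$

with all $J_i$ spherical. Let $w(\sigma)$ be the shortest element of $wW_{J_0}$. The map $\sigma\mapsto w(\sigma)$ has fibres of bounded size. If $\sigma'$ is a face of $\sigma$, then $w(\sigma')$ is a prefix of $w(\sigma)$ at bounded distance from it.

Call a linear map $\alpha$ on simplicial chains *descending* if $\alpha\sigma$ involves only simplices $\sigma'$ for which $w(\sigma')$ is a prefix of $w(\sigma)$. The boundary map $\partial$ is descending.

**Lemma 8.** *There is a descending map $h$ of degree one such that $\partial h+h\partial=1$ in positive degrees and $\|h\sigma\|_1\le K(1+|w(\sigma)|)$.*

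*Proof.* The *hull* of a subset of $W$ is the intersection of the half-spaces containing it. A set is *convex* if it equals its hull. For $Y\subset W$, let $\Sigma(Y)$ be the subcomplex of simplices whose smallest coset meets $Y$.

If $Y$ is finite, nonempty and convex, then $\Sigma(Y)$ is contractible. We recall the standard argument. Translate so that $e\in Y$; then $Y$ is closed under taking prefixes. Add the complexes $\Sigma(\{w\})$, $w\in Y$, in order of length. Each is a simplicial cone. For $w\ne e$, it is attached along the order complex of the spherical sets $J$ that meet $J(w)=\{s:|ws|<|w|\}$. Since $J(w)$ is spherical and nonempty, the inclusions $J\supset J\cap J(w)\subset J(w)$ contract this complex.

Using (F4), let $Y_j(\sigma)$ be the hull of

$$\{\phi_j(w(\sigma')):\sigma'\text{ a face of }\sigma,\text{ including }\sigma\},$$

and let $Y_j'(\sigma)$ be the hull of $Y_j(\sigma)\cup Y_{j+1}(\sigma)$. These sets have three properties.

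- They increase with $\sigma$.
- They consist of prefixes of $w(\sigma)$, because the set of these prefixes is the hull of $\{e,w(\sigma)\}$.
- Their cardinalities are uniformly bounded. Indeed, they are hulls of sets of bounded diameter. Boundedly many half-spaces split such a set, so its hull has bounded diameter.

Thus $\Sigma(Y_j(\sigma))$ and $\Sigma(Y_j'(\sigma))$ are acyclic carriers with finitely many isomorphism types. In them, every reduced cycle $c$ bounds a chain of $\ell^1$-norm at most $K\|c\|_1$.

The acyclic carrier construction, by induction on dimension, now gives augmentation-preserving chain maps $f_j$ carried by $\Sigma(Y_j(\cdot))$ and maps $h_j$ carried by $\Sigma(Y'_j(\cdot))$, such that

$$\partial h_j+h_j\partial=f_{j+1}-f_j,\qquad \|f_j\sigma\|_1\le K,\qquad\|h_j\sigma\|_1\le K .$$

On the subcomplex $\{\sigma:|w(\sigma)|\le j\}$ we have $w(\sigma)\in Y_j(\sigma)$, so there we take $f_j=1$ and $h_j=0$.

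The map $f_0$ is carried by $\Sigma(\{e\})$. Let $h_{-1}$ be a uniformly bounded homotopy, with the same carrier, from the chain map of a constant map to $f_0$. Then $h=\sum_{j\ge-1}h_j$ has the required properties. ∎

### Proof of Theorem 7

Consider the complex

$$\mathcal X_k=\bigoplus_{\substack{J_0\subsetneq\dots\subsetneq J_k\\\text{spherical}}}\ell^2W\otimes_{\mathcal H_{J_0}}V .$$

Its differential is the alternating sum of the natural maps obtained by omitting one $J_i$. It commutes with the left action of $M$. We identify $\mathcal X_k$ with the $V$-valued $\ell^2$-chains on $\Sigma$, by letting $\sigma\otimes v$ correspond to $\delta_{w(\sigma)}\otimes v$ in the summand indexed by the type $(J_0,\dots,J_k)$ of $\sigma$.

For a descending map $\alpha\sigma=\sum\alpha_{\sigma'\sigma}\sigma'$, define on finitely supported chains

$$\alpha^\pi(\sigma\otimes v)=\sum_{\sigma'}\alpha_{\sigma'\sigma}\ \sigma'\otimes\pi\big(T_{w(\sigma')^{-1}w(\sigma)}\big)v .$$

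Since $T$ is multiplicative on reduced pairs, $(\alpha_1\alpha_2)^\pi=\alpha_1^\pi\alpha_2^\pi$. The differential of $\mathcal X$ is $\partial^\pi$. Hence

$$\partial^\pi h^\pi+h^\pi\partial^\pi=1\tag{10}$$

on finitely supported chains of positive degree.

Put $\|c\|_*^2=\sum_\sigma(1+|w(\sigma)|)^2\|c_\sigma\|^2$. Applying Cauchy–Schwarz to each coefficient of $h^\pi c$ gives

$$\|h^\pi c\|^2\le K\Big(\sum_u\|\pi(T_u)\|^2\Big)\sum_{\sigma',\sigma}|h_{\sigma'\sigma}|^2\|c_\sigma\|^2\le K_\pi\|c\|_*^2 .$$

The map $\partial^\pi$ is bounded for both $\|\cdot\|$ and $\|\cdot\|_*$. So (10) extends to all $c$ of positive degree with $\|c\|_*<\infty$.

Now consider the finite-dimensional subcomplex $z_{\pi'}\mathcal X$, whose summands are $Mz_{\pi'}\otimes_{\mathcal H_{J_0}}V$. The sequence $\sum_{|w|=n}\|\pi'(T_w)\|^2$ is submultiplicative and tends to zero, so it decays exponentially. For $\xi\in Mz_{\pi'}$ we have $|\langle\xi,\delta_w\rangle|\le K_\xi\|\pi'(T_w)\|$. Hence every $c\in z_{\pi'}\mathcal X$ has $\|c\|_*<\infty$.

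If such a $c$ is a cycle of positive degree, (10) gives $c=\partial^\pi(z_{\pi'}h^\pi c)$. So $z_{\pi'}\mathcal X$ has no homology in positive degrees.

Its homology in degree zero is the quotient of $Mz_{\pi'}\otimes V$ by the balancing relations for all the $\mathcal H_J$. These algebras generate $\mathcal H$, so the quotient is $Mz_{\pi'}\otimes_{\mathcal H}V$.

Finally, $Mz_{\pi'}\cong\operatorname{End}V'$. So for every unital subalgebra $\mathcal B\subset\mathcal H$,

$$\dim\big(Mz_{\pi'}\otimes_{\mathcal B}V\big)=\dim V'\cdot\dim\operatorname{Hom}_{\mathcal B}(V,V').$$

Taking the Euler characteristic of $z_{\pi'}\mathcal X$ and dividing by $\dim V'$ gives (9). ∎

**Remark.** Unlike in the right-angled case, $M_d$ need not be abelian. For $W=S_3*\mathbb Z/2$, with the parameter of the last generator small enough, [Ue, Thm. 4.1] shows that $M_d$ contains $M_2(\mathbb C)$.
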